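\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[The 4D parabolic Anderson model]{The weak coupling limit of the 4D parabolic Anderson model with exclusion interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

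\begin{abstract}
We study the equation $\partial_tu=\kappa\Delta u+\gamma(\xi-\rho)u$ on $\Z^4$, where $\xi$ is the stationary symmetric simple exclusion process of density $\rho$. Its diffusive scaling limit is known in dimensions two and three, while dimension four is critical. We determine the limit at length scale $N$ for $\gamma=\beta/\sqrt{\log N}$ and every $\beta>0$. The normalised solution converges to the solution of a heat equation with an explicit diffusivity, strictly smaller than $\kappa$. Its fluctuations are Gaussian, and its value at a point is asymptotically log-normal. The main new ingredient is an estimate, uniform in time, on the covariances of the exclusion process tilted by an arbitrary small potential.
\end{abstract}

\maketitle

\section{Introduction}

The parabolic Anderson model with exclusion interaction is the equation
\begin{equation}\label{eq:PAM}
\partial_tu(t,x)=\kappa\Delta u(t,x)+\gamma\,\bar\xi_t(x)u(t,x),\qquad x\in\Z^d,\ t\ge0 .
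\end{equation}
Here $\kappa,\gamma>0$, $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$ and $\bar\xi=\xi-\rho$. The environment $\xi$ is the symmetric simple exclusion process. Its generator is
\[
Lf(\eta)=\sum_{\{x,y\}}[f(\eta^{x,y})-f(\eta)],\qquad \eta\in\{0,1\}^{\Z^d},
\]
where the sum is over nearest-neighbour bonds and $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. We start $\xi$ from the reversible Bernoulli measure $\nu_\rho$, $\rho\in(0,1)$, and set $\chi=\rho(1-\rho)$. Exchanging particles and holes flips the sign of $\gamma$, so \eqref{eq:PAM} describes traps as well as catalysts.

By \cite{Rav92}, the field $Y^N_t(f)=N^{-d/2}\sum_xf(x/N)\bar\xi_{N^2t}(x)$ converges in law, in the Skorokhod space of paths with values in $\mathcal S'(\R^d)$, to the stationary solution of
\[
\partial_tY=\Delta Y+\sqrt{2\chi}\,\operatorname{div}\dot W ,
\]
where $\dot W$ is a vector of space-time white noises. In the equation for $u(N^2t,Nx)$, the field $Y^N$ appears with the factor $\gamma N^{2-d/2}$. For $d<4$ one therefore takes $\gamma=N^{d/2-2}$. With this choice, the renormalised solution on the torus converges to that of $\partial_tu=\Delta u+Yu$ (for $\kappa=1$). This was proved by Erhard and Hairer \cite{EH24} for $d=3$ and by Erhard, Hairer and Xu \cite{EHX24} for $d=2$.

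Both proofs use regularity structures. These reduce the problem to finitely many terms of an expansion, and thus to cumulants of $\xi$ of bounded order. For $d=4$ the exponent $2-d/2$ vanishes and there is no such reduction. Each dyadic scale between $1$ and $N$ contributes an amount of order $\gamma^2$, so that terms of all orders matter as soon as $\gamma^2\log N$ is of order one. To our knowledge, no scaling limit of \eqref{eq:PAM} was known in this dimension. We obtain one for every value of $\gamma^2\log N$.

From now on $d=4$. Fix $\beta>0$ and a bounded continuous $u_0\colon\R^4\to\R$. Let $u$ be the solution of \eqref{eq:PAM} given by the Feynman--Kac formula, with
\[
\gamma=\beta/\sqrt{\log N},\qquad u(0,x)=u_0(x/N).
\]
Write $Z_T$ for the value of $\E u(T,0)$ when $u_0\equiv1$, and set
\[
u^N(t,x)=\frac{u(N^2t,\lfloor Nx\rfloor)}{Z_{N^2t}},\qquad (f,\varphi)_N=N^{-4}\sum_{x\in N^{-1}\Z^4}f(x)\varphi(x).
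\]
Define $D\in(0,\kappa)$ and $\sigma>0$ by
\begin{equation}\label{eq:constants}
\int_D^\kappa\frac{(1+r)^3}{r^2}\,dr=\frac{\chi\beta^2}{8\pi^2},\qquad \sigma^2=\int_D^\kappa\frac{(1+r)^2}{r^3}\,dr .
\end{equation}
Finally, let $P_t=e^{tD\Delta}$ be the heat semigroup on $\R^4$ and $\bar u(t)=P_tu_0$.

\begin{theorem}\label{thm:main}
Let $\rho\in(0,1)$ and $\kappa,\beta>0$. For $t>0$, $x\in\R^4$ and $\varphi\in C_c^\infty(\R^4)$, the following hold as $N\to\infty$.
\begin{enumerate}
\item[(i)] $(u^N(t),\varphi)_N\to\int\bar u(t,y)\varphi(y)\,dy$ in $L^2$.
\item[(ii)] Jointly for any finite number of pairs $(t,\varphi)$,
\[
\sqrt{\log N}\,\big(u^N(t)-\E u^N(t),\varphi\big)_N\ \longrightarrow\ \beta\int_0^tY_r\big(\bar u(r)\,P_{t-r}\varphi\big)\,dr\quad\text{in law.}
\]
The limit is the solution of $\partial_t\mathcal U=D\Delta\mathcal U+\beta\bar uY$, $\mathcal U(0)=0$, tested against $\varphi$.
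\item[(iii)] $u^N(t,x)\to\bar u(t,x)\,e^{\sigma G-\sigma^2/2}$ in law, where $G$ is a standard Gaussian.
\end{enumerate}
\end{theorem}

\begin{remark}
There is no critical value of $\beta$. As $\beta\to\infty$, \eqref{eq:constants} gives $D\sim8\pi^2/(\chi\beta^2)$ and $\sigma^2\sim1/(2D^2)$. Dividing by $Z_{N^2t}$ plays the role of the renormalisation in \cite{EH24,EHX24}: by \eqref{eq:Z} below, $\log Z_{N^2t}=C_Nt+O(1)$ for constants $C_N$.
\end{remark}

Logarithmically weak coupling has been studied for several critical equations with Gaussian noise. For noise that is white in time, see \cite{CSZ17} for the planar stochastic heat equation, \cite{DHL25} for long-range noise, and \cite{CET23} for the anisotropic KPZ equation, where the diffusivity is also renormalised explicitly. The four-dimensional Anderson model with time-independent white noise is treated in \cite{GR26,DS26}. Gaussian potentials with finite range in time are treated in \cite{GRZ18} for $d\ge3$ and in \cite{Kot24} for $d=2$. For particle environments, \cite{ADS24} proves an annealed invariance principle for a walk among independent moving traps, in $d\ge6$ and at small coupling.

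Our noise is not Gaussian, and its time correlations decay only like $t^{-2}$. This slow decay is what changes $\kappa$ into $D$. As in \cite{GRZ18}, we average over the environment in the Feynman--Kac formula and obtain a self-interacting walk. The key step is to show that, whatever the path, its self-interaction is that of a Gaussian environment up to an error smaller by a factor $\gamma$. We do this without any expansion. The stability of generating polynomials \cite{BBL09} bounds third cumulants by covariances, and this closes the hierarchy of correlation functions at the second level.

\subsection{Structure of the article}
Section~\ref{s:proof} derives Theorem~\ref{thm:main} from a covariance estimate for the tilted exclusion process and from two results on the self-interacting walk. The covariance estimate is proved in Section~\ref{s:cov}, and the walk is analysed in Section~\ref{s:walk}.

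\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on fixed parameters. Set
\[
\ell_t=1+\sqrt t,\qquad\la x\ra=1+|x|,\qquad K(t,x)=(1+\sqrt{|t|}+|x|)^{-4}.
\]
Let $p_t=e^{t\Delta}\delta_0$ on $\Z^4$. Its Fourier transform is $e^{-t\omega(q)}$, where $\omega(q)\asymp|q|^2$ on the torus $[-\pi,\pi]^4$. We use the local limit theorem and the standard bounds
\[
p_t(x)\lesssim K(t,x),\quad\|p_t\|_r\lesssim\ell_t^{-4+4/r},\quad\|\nabla p_t\|_2\lesssim\ell_t^{-3},\quad\|\nabla p_t\|_\infty\lesssim\ell_t^{-5},
\]
as well as $p_t(x)\gtrsim t^{-2}$ for $t\ge1$ and $|x|\lesssim\sqrt t$.

\section{Proof of the main result}\label{s:proof}

A \emph{potential} is a measurable function $V\colon[0,\infty)\times\Z^4\to\R$ that vanishes for large times and satisfies $\|V\|:=\sup_t\sum_x|V_t(x)|<\infty$. Put
\[
\bar\xi(V)=\int\sum_xV_t(x)\bar\xi_t(x)\,dt,\qquad F(V)=\log\E e^{\bar\xi(V)},\qquad M(V)=e^{\bar\xi(V)-F(V)} .
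\]
We write $\E^V$ and $\Cov^V$ for the expectation and covariance under the measure with density $M(V)$. For $V=0$, the covariance of $\xi_s(x)$ and $\xi_t(y)$ is $\chi p_{|t-s|}(y-x)$. Our main estimate says that a small tilt hardly changes this, however long it acts.

\begin{theorem}\label{thm:cov}
There are constants $\gamma_0,C>0$ with the following property. If $\|V\|\le\gamma_0$ and $V$ vanishes after time $t$, then for all $0\le s\le t$ and $x,y\in\Z^4$,
\[
\big|\Cov^V(\xi_s(x),\xi_t(y))-\chi p_{t-s}(y-x)\big|\le C\|V\|\,K(t-s,y-x).
\]
\end{theorem}

For two potentials, let $I(V,V')=F(V+V')-F(V)-F(V')$, so that
\begin{equation}\label{eq:MM}
\E[M(V)M(V')]=e^{I(V,V')}.
\end{equation}
Let
\[
p[V,V']=\iint\sum_{x,y}V_s(x)V'_t(y)\,p_{|t-s|}(y-x)\,ds\,dt ,
\]
and define $K[V,V']$ in the same way from $|V|$, $|V'|$ and $K$.

\begin{corollary}\label{cor:F}
If $\|V\|+\|V'\|\le\gamma_0$, then
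\begin{align*}
|I(V,V')-\chi p[V,V']|&\lesssim(\|V\|+\|V'\|)K[V,V'],\\
|F(V)-\tfrac12\chi p[V,V]|&\lesssim\|V\|K[V,V].
\end{align*}
In particular $|I(V,V')|\lesssim K[V,V']$.
\end{corollary}

\begin{proof}
Let $m^V_t(y)=\E^{V\one_{[0,t]}}\bar\xi_t(y)$. Differentiating $F(V\one_{[0,t]})$ in $t$ gives
\begin{equation}\label{eq:Fm}
F(V)=\int\sum_yV_t(y)m_t^V(y)\,dt .
\end{equation}
Hence $I(V,V')$ is the sum of $\int\sum_yV_t(y)(m_t^{V+V'}-m_t^V)(y)\,dt$ and of the same term with $V$ and $V'$ exchanged. Moreover,
\[
(m^{V+V'}_t-m^V_t)(y)=\int_0^1\!\!\int_0^t\sum_xV_s'(x)\Cov^{(V+\theta V')\one_{[0,t]}}(\xi_s(x),\xi_t(y))\,ds\,d\theta .
\]
Theorem~\ref{thm:cov} now gives the first bound. The second follows in the same way, since $m^0=0$.
\end{proof}

Let $\mathbf P$ be the law of the walk with generator $\kappa\Delta$ started at $0$. For a path $X$ on $[0,T]$, set $V^X_s(x)=\gamma\one\{X_s=x,\ s\le T\}$, so that $\|V^X\|=\gamma$. The \emph{annealed walk} has the law
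\[
Q_T(dX)=Z_T^{-1}e^{F(V^X)}\,\mathbf P(dX).
\]
We study it in the regime
\begin{equation}\label{eq:regime}
\gamma\to0,\qquad T\to\infty,\qquad\frac{\chi\gamma^2\log T}{16\pi^2}\to a\in[0,\infty).
\end{equation}
Let $\cD\colon[0,\infty)\to(0,\kappa]$ be the solution of
\begin{equation}\label{eq:ODE}
\cD'=-\psi(\cD),\qquad\cD(0)=\kappa,\qquad\psi(r)=\frac{r^2}{(1+r)^3}.
\end{equation}

\begin{theorem}\label{thm:clt}
In the regime \eqref{eq:regime}, the law of $(T^{-1/2}X_{Tr})_{r\in[0,1]}$ under $Q_T$ converges to that of the Brownian motion with generator $\cD(a)\Delta$.
\end{theorem}

\begin{proposition}\label{prop:two}
Assume \eqref{eq:regime}, and let $X,X'$ be independent with law $Q_T$. Bounds \textup{(a)} and \textup{(b)} hold for small $\gamma$, uniformly over potentials $V'$ with $\|V'\|\le\gamma$.
\begin{enumerate}
\item[(a)] For each $c>0$, $\E\exp(cK[V^{x+X},V'])\lesssim1$, uniformly in $x\in\Z^4$.
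\item[(b)] If $x$ is independent of $X$ and uniform on a box of side $\asymp\sqrt T$, then $\E K[V^{x+X},V']^2\lesssim\gamma^4$.
\item[(c)] $\displaystyle\chi p[V^X,V^{X'}]\to\int_0^a\frac{db}{\cD(b)(1+\cD(b))}$ in $L^1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $T=N^2t$. Then \eqref{eq:regime} holds with $a=\chi\beta^2/(8\pi^2)$. By \eqref{eq:constants} we have $\cD(a)=D$, and the integral in Proposition~\ref{prop:two}(c) equals $\sigma^2$. Reversing the time of $\xi$ on $[0,T]$ preserves its law. In terms of the reversed environment, the Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
u^N(t,x/N)=\int u_0\Big(\frac{x+X_T}N\Big)M(V^{x+X})\,Q_T(dX),\qquad x\in\Z^4 .
\end{equation}
Since $\E M=1$, Theorem~\ref{thm:clt} shows that $\E u^N(t,\cdot)\to\bar u(t,\cdot)$ locally uniformly.

\emph{Proof of (i) and (ii).} Let $B\subset\Z^4$ be a box of side $\asymp N$ containing the support of $\varphi(\cdot/N)$. Let $\pi$ be the law of a path started uniformly in $B$, with increments of law $Q_T$. Then
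\[
S:=(u^N(t),\varphi)_N=\int g(X)M(V^X)\,\pi(dX),\qquad g(X)=\frac{|B|}{N^4}\varphi\Big(\frac{X_0}N\Big)u_0\Big(\frac{X_T}N\Big),
\]
and $g$ is bounded uniformly in $N$. Set $\bar V=\int g(X)V^X\pi(dX)$. We claim that
\begin{equation}\label{eq:linear}
\E\big(S-\E S-\bar\xi(\bar V)\big)^2=o(\gamma^2).
\end{equation}
Write $\cK=K[V^X,V^{X'}]$. Under $\pi\otimes\pi$, Proposition~\ref{prop:two} shows that $\|\cK\|_2\lesssim\gamma^2$ and that every exponential moment of $\cK$ is bounded. Thus $\|\cK^2e^{C\cK}\|_1\le\|\cK\|_2\|\cK e^{C\cK}\|_2=o(\gamma^2)$. By \eqref{eq:MM} and Corollary~\ref{cor:F},
\[
\Var S=\iint g(X)g(X')\big(e^{I(V^X,V^{X'})}-1\big)\,d\pi\,d\pi=\chi p[\bar V,\bar V]+o(\gamma^2).
\]
This is $O(\gamma^2)$, which proves (i). Next, $\E[M(V^X)\bar\xi(\bar V)]=\partial_\theta I(V^X,\theta\bar V)|_{\theta=0}$. The corollary therefore gives $\Cov(S,\bar\xi(\bar V))=\chi p[\bar V,\bar V]+O(\gamma^3)$. Since $\Var\bar\xi(\bar V)=\chi p[\bar V,\bar V]$, the claim \eqref{eq:linear} follows.

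Let $f_r=\bar u(r)P_{t-r}\varphi$ and $\hat V_s(x)=\gamma N^{-4}f_{t-s/N^2}(x/N)$ for $s\le T$. Both $\bar V$ and $\hat V$ have norm $O(\gamma)$ and are pointwise $O(\gamma N^{-4})$; for $\bar V$ this is because $\pi(X_s=x)\le1/|B|$. Pairs of times at distance at most $\delta N^2$ therefore contribute $O(\delta\gamma^2)$ to $p[\bar V-\hat V,\bar V-\hat V]$.

For the other pairs, $N^4p$ is uniformly close to a bounded continuous function of the rescaled variables. By Theorem~\ref{thm:clt}, the diffusively rescaled measures $\gamma^{-1}N^{-2}\bar V$ and $\gamma^{-1}N^{-2}\hat V$ have the same weak limit $f_{t-s}(y)\,ds\,dy$, and their total variation measures are bounded and tight. These pairs thus contribute $o(\gamma^2)$.

It follows that \eqref{eq:linear} also holds with $\hat V$ in place of $\bar V$. In the original direction of time, $\bar\xi(\hat V)$ is $\gamma\int_0^tY^N_r(f_r)\,dr$. The map $r\mapsto f_r$ is continuous from $(0,t]$ to the Schwartz space, and the integral over $[0,\delta]$ is $O(\delta)$ in $L^2$. So (ii) follows from the convergence of $Y^N$.

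\emph{Proof of (iii).} By translation invariance of $\xi$ we may start the paths at $0$. Now let $\bar V=\int V^XQ_T(dX)$, and let $X,X'$ be independent with law $Q_T$. Averaging Proposition~\ref{prop:two}(c) shows that $\chi p[V^X,\bar V]\to\sigma^2$ in $L^1$ and $\chi p[\bar V,\bar V]\to\sigma^2$. By Corollary~\ref{cor:F} and Proposition~\ref{prop:two}(a), each of
\[
e^{I(V^X,V^{X'})},\qquad e^{I(V^X,\bar V)},\qquad e^{I(\bar V,\bar V)}
\]
then converges to $e^{\sigma^2}$ in $L^1$. Expanding the square and using \eqref{eq:MM} and \eqref{eq:FK}, we get
\[
\E\big(u^N(t,x)-\bar u(t,x)M(\bar V)\big)^2\to0 .
\]
The corollary also gives $F(\theta\bar V)\to\theta^2\sigma^2/2$ for every real $\theta$. Hence $\bar\xi(\bar V)\to\sigma G$ and $M(\bar V)\to e^{\sigma G-\sigma^2/2}$ in law.
\end{proof}

\section{Covariance estimate}\label{s:cov}

In this section $\gamma=\|V\|$. By approximation we may assume that $V$ is supported on finitely many sites. Let $\mu_t$ be the law of $\xi_t$ under $\E^{V\one_{[0,t]}}$. For local functions $\phi$,
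\begin{equation}\label{eq:forward}
\partial_t\mu_t(\phi)=\mu_t(L\phi)+\sum_zV_t(z)\Cov_{\mu_t}(\phi,\eta(z)).
\end{equation}
Write $m_t(y)$, $C_t(y,y')$ and $C_t(y,y',z)$ for the first three joint cumulants of the occupation variables under $\mu_t$.

Fix $s$ and $x$. For $c=\pm1$, define the signed measure $A_c\mu$ by
\[
(A_c\mu)(\phi)=\mu\big(c^{\eta(x)}[\phi(\eta^{x\to1})-c\,\phi(\eta^{x\to0})]\big),
\]
where $\eta^{x\to i}$ is $\eta$ with the value at $x$ set to $i$. Start from $\mu_s-\theta A_c\mu_s$ at time $s$, evolve with the exclusion dynamics and the weight given by $V$, and normalise the mass to one. For small real $\theta$, this defines a solution $\mu_t^\theta$ of \eqref{eq:forward} for $t\ge s$. Its \emph{response} is
\[
\delta^c_t(y)=-\partial_\theta m_t^\theta(y)|_{\theta=0},\qquad\delta_t^c(y,z)=-\partial_\theta C^\theta_t(y,z)|_{\theta=0}.
\]
Since $A_1\mu-A_{-1}\mu=(4\eta(x)-2)\mu$, the Markov property gives
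\begin{equation}\label{eq:split}
\Cov^{V\one_{[0,t]}}(\xi_s(x),\xi_t(y))=\tfrac14\big(\delta^1_t(y)-\delta_t^{-1}(y)\big).
\end{equation}
The initial values are $\delta^1_s(y)=\one\{y=x\}$ and $\delta^{-1}_s(y)=\one\{y=x\}-4C_s(x,y)$. We split the covariance in this way because each of the two terms satisfies the following inequality.

\begin{lemma}\label{lem:three}
For distinct $y,y',z$ and $c=\pm1$,
\begin{align*}
C_t(y,y',z)^2&\le4\,|C_t(y,y')C_t(y,z)C_t(y',z)|,\\
\delta_t^c(y,z)^2&\le4\,|\delta^c_t(y)\delta^c_t(z)C_t(y,z)| .
\end{align*}
\end{lemma}

\begin{proposition}\label{prop:equal}
If $\gamma$ is small enough, then for all $t\ge0$ and $y,y'\in\Z^4$,
\[
\big|C_t(y,y')-\chi\one\{y=y'\}\big|\lesssim\gamma\la y-y'\ra^{-5}.
\]
\end{proposition}

We also need a qualitative fact. For fixed $V$ and on bounded time intervals, $C_t(y,y')$ and $\delta^c_t(y)$ decay faster than any power of $|y-y'|$ and $|y|$ respectively. Indeed, in the stirring construction the trajectory at a site is determined, outside an event of probability $O(e^{-r})$, by the initial values and clocks within distance $r$. The occupation of a site far from $x$, from the support of $V$ and from the other site under consideration is thus almost independent of all other factors in the expectation. We use this fact only to know that the weighted suprema below are finite and continuous in time.

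Throughout the section, $f(y)=\la y\ra^{-5/2}$. Note that $\|f\|_{5/3}<\infty$.

\subsection{Proof of Theorem~\ref{thm:cov}}
We first deduce the theorem from the two statements above. Drop $c$ from the notation, and shift coordinates so that $(s,x)=(0,0)$. Differentiating \eqref{eq:forward} in $\theta$ gives
\[
\partial_r\delta_r(y)=\Delta\delta_r(y)+\sum_zV_r(z)\delta_r(y,z).
\]
For small $\gamma$, Proposition~\ref{prop:equal} gives $|C_r(y,z)|\le f(y-z)^2$. Hence Lemma~\ref{lem:three} yields
\[
|\delta_r(y,z)|\le2|\delta_r(y)\delta_r(z)|^{1/2}f(y-z).
\]
This also holds for $y=z$, because $\delta_r(y,y)=(1-2m_r(y))\delta_r(y)$. Let $\|\delta\|_*=\sup_{r\le t,\,y}|\delta_r(y)|/K(r,y)$. By Duhamel's formula,
\begin{equation}\label{eq:duh}
|\delta_r(y)-p_r*\delta_0(y)|\le2\gamma\|\delta\|_*\int_0^r\sup_z\sum_{y'}\frac{p_{r-h}(y-y')\,f(y'-z)}{n(h,y')^2\,n(h,z)^2}\,dh ,
\end{equation}
where $n(h,y)=1+\sqrt h+|y|$.

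We claim that the integral is $\lesssim R^{-4}=K(r,y)$, where $R=n(r,y)$. We split the sum into three parts and bound each uniformly in $z$.

\emph{Terms with $n(h,y')\le R/2$.} Here $n(r-h,y-y')\ge R/2$, so $p_{r-h}(y-y')\lesssim R^{-4}$. By H\"older's inequality these terms sum to at most
\[
CR^{-4}\ell_h^{-2}\|n(h,\cdot)^{-2}\|_{5/2}\|f\|_{5/3}\lesssim R^{-4}\ell_h^{-12/5}.
\]

\emph{Terms with $n(h,y')>R/2$, when $n(h,z)\ge R/4$.} These sum to at most
\[
CR^{-4}\|p_{r-h}\|_{5/2}\|f\|_{5/3}\lesssim R^{-4}\ell_{r-h}^{-12/5}.
\]

\emph{Terms with $n(h,y')>R/2$, when $n(h,z)<R/4$.} Here $|y'-z|\ge R/4$, so these terms sum to at most $CR^{-9/2}\ell_h^{-2}$.

The claim follows, since $\int_0^\infty\ell_h^{-12/5}dh<\infty$ and $\int_0^r\ell_h^{-2}dh\lesssim\log(2R)$.

We also have $p_r*\la\cdot\ra^{-5}(y)\lesssim K(r,y)$. For $|y|\le\ell_r$ this follows from the bound on $\|p_r\|_\infty$, and otherwise by splitting the convolution at $|y'|=|y|/2$. As $|\delta_0|\lesssim\la\cdot\ra^{-5}$, \eqref{eq:duh} gives $\|\delta\|_*\le C+C\gamma\|\delta\|_*$. For small $\gamma$ we obtain $\|\delta\|_*\lesssim1$, and so the left side of \eqref{eq:duh} is $O(\gamma K(r,y))$.

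By \eqref{eq:split}, the covariance equals $p_t*C_0(0,\cdot)(y)+O(\gamma K(t,y))$. Proposition~\ref{prop:equal} now completes the proof.\qed

\subsection{Stable polynomials}
A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane $\mathbb H$. It is \emph{multi-affine} if it has degree at most one in each variable. By Hurwitz's theorem, a limit of stable polynomials of bounded degree is stable or zero, and the same holds when a variable is set to a real value.

We use the following result; see \cite{BBL09} and \cite[Theorem~5.1]{Lig09}. \emph{If $g$ is multi-affine and stable, and $g'$ is obtained from $g$ by exchanging two variables, then every convex combination of $g$ and $g'$ is stable.} The next lemma is a form of the Rayleigh inequalities of \cite{Bra07}.

\begin{lemma}\label{lem:disc}
Let $g$ be a stable multi-affine polynomial in three variables with real coefficients. At a real point where $g\ne0$, let $c_{ij}$ and $c_{123}$ be the mixed partial derivatives of $\log|g|$. Then $c_{123}^2\le4|c_{12}c_{13}c_{23}|$.
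\end{lemma}

\begin{proof}
We may assume that the point is $0$ and that $g(0)=1$. Let $b_i=\partial_ig(0)$. The maps $v\mapsto v/(1-b_iv)$ preserve $\mathbb H$, so
\[
\tilde g(v)=\prod_i(1-b_iv_i)\;g\Big(\frac{v_1}{1-b_1v_1},\frac{v_2}{1-b_2v_2},\frac{v_3}{1-b_3v_3}\Big)
\]
is stable and multi-affine. Its gradient at $0$ vanishes, and its logarithm has the same mixed derivatives at $0$ as $\log g$. Hence $\tilde g=1+\sum_{i<j}c_{ij}v_iv_j+c_{123}v_1v_2v_3$.

A real polynomial $1+a_1v_1+a_2v_2+a_{12}v_1v_2$ can be stable only if $a_1a_2\ge a_{12}$. Otherwise its root $v_2=-(1+a_1v_1)/(a_2+a_{12}v_1)$ would lie in $\mathbb H$ for $v_1\in\mathbb H$. Applying this to $\tilde g(\cdot,\cdot,r)$ gives
\[
c_{13}c_{23}r^2-c_{123}r-c_{12}\ge0\qquad\text{for all }r\in\R .
\]
The discriminant of this quadratic is therefore nonpositive, which is the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
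It suffices to treat the exclusion process in a finite box, since the inequalities pass to the limit. The generating polynomial $\sum_\eta\mu(\eta)\prod_y\zeta_y^{\eta(y)}$ of a product measure is stable. Running the dynamics of one bond takes a convex combination as above. Multiplying the measure by $e^{b\eta(y)}$ dilates $\zeta_y$ by a positive factor. By Trotter's formula, the weighted evolution therefore preserves stability, also in the presence of an additional variable. In particular, the generating polynomial of $\mu_t$ is stable.

Let $g$ be the generating polynomial of $\mu_s$. Write $g=g_0+\zeta g_1$, where $\zeta=\zeta_x-c$ and $g_0,g_1$ do not depend on $\zeta_x$. The generating polynomial of $A_c\mu_s$ is $\zeta g_0$. That of $\mu_s-\theta A_c\mu_s$ is therefore
\[
(1-\theta\zeta)g_0+\zeta g_1=\zeta\,(\zeta^{-1}-\theta)\Big(g_0+\frac{g_1}{\zeta^{-1}-\theta}\Big).
\]
If $\zeta,\theta\in\mathbb H$, then $(\zeta^{-1}-\theta)^{-1}\in\mathbb H$. So this polynomial is stable and multi-affine in $(\theta,(\zeta_y)_y)$, and it remains so at all later times.

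Joint cumulants of distinct sites are mixed derivatives of the logarithm of the generating polynomial at the point where all $\zeta_y$ equal $1$. We set the irrelevant variables to $1$ and apply Lemma~\ref{lem:disc}, first to $(\zeta_y,\zeta_{y'},\zeta_z)$ and then to $(\theta,\zeta_y,\zeta_z)$ at $\theta=0$.
\end{proof}

\subsection{Comparison with independent random walks}
It remains to prove Proposition~\ref{prop:equal}. We use Duhamel's formula to compare two exclusion particles with two independent walks; see \cite{FPSV91,Lig09,EHX24} for this technique.

Let $L^{(2)}$ and $p^{(2)}$ be the generator and the transition function of two labelled stirring particles. By \cite[Theorem~3.1]{Lan05}, $\sup p_h^{(2)}\lesssim\ell_h^{-8}$. The kernel is symmetric and each particle is a simple random walk. Splitting at time $h/2$ therefore gives
\begin{equation}\label{eq:p2}
p^{(2)}_h\big((x,y),(x',y')\big)\lesssim\ell_h^{-8}\,b(x-x')^2\,b(y-y')^2,\qquad b(u)=\la u/\ell_h\ra^{-10}.
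\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:equal}]
The generator $L^{(2)}$ differs from that of independent walks only at neighbouring sites. Applied to $m\otimes m$, the difference is $-\one\{x\sim y\}(m(x)-m(y))^2$. So \eqref{eq:forward} gives, for $x\ne y$,
\begin{align}
\partial_tm_t(x)&=\Delta m_t(x)+\sum_zV_t(z)C_t(x,z),\label{eq:m}\\
\partial_tC_t(x,y)&=L^{(2)}C_t(x,y)-\one\{x\sim y\}(m_t(x)-m_t(y))^2+\sum_zV_t(z)C_t(x,y,z).\label{eq:C}
\end{align}
The initial values are $m_0=\rho$ and $C_0(x,y)=0$.

Let $t_*\le\infty$ be the first time at which $\sup_{x\ne y}\la x-y\ra^5|C_t(x,y)|$ reaches $1$. For $t\le t_*$, the last term of \eqref{eq:m} is $O(\gamma)$ in $\ell^1(\Z^4)$. Both $\|p_h\|_\infty$ and $\|\nabla p_h\|_2$ are integrable in $h$, so
\begin{equation}\label{eq:mbound}
\|m_t-\rho\|_\infty+\|\nabla m_t\|_2\lesssim\gamma .
\end{equation}
For such $t$, Lemma~\ref{lem:three} gives $|C_t(x,y,z)|\le2f(x-y)f(x-z)f(y-z)$. This also holds for $z\in\{x,y\}$, since $C_t(x,y,x)=(1-2m_t(x))C_t(x,y)$.

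We apply $p_h^{(2)}$ to the two source terms of \eqref{eq:C} and write $\ell=\ell_h$. By \eqref{eq:p2} and \eqref{eq:mbound}, the first one gives at most $C\gamma^2(\ell+|x-y|)^{-8}$.

For the second one, let $g_u(v)=b(u-v)f(v)$. Since $15/4<4$,
\[
\|g_u\|_{3/2}^{3/2}=\sum_v\la(u-v)/\ell\ra^{-15}\la v\ra^{-15/4}\lesssim\ell^4(\ell+|u|)^{-15/4}.
\]
Using $b(u)b(v)\le b(u-v)$ and then Young's inequality, we find
\begin{align*}
\sum_{x'\ne y'}p_h^{(2)}\big((x,y),(x',y')\big)|C_t(x',y',z)|
&\lesssim\ell^{-8}\sum_{x',y'}g_{x-y}(x'-y')\,g_{x-z}(x'-z)\,g_{y-z}(y'-z)\\
&\lesssim\big[(\ell+|x-y|)(\ell+|x-z|)(\ell+|y-z|)\big]^{-5/2}\\
&\lesssim\ell^{-5/2}\la x-y\ra^{-5}.
\end{align*}
The last step uses $\max(|x-z|,|y-z|)\ge|x-y|/2$.

Since $\int_0^\infty\ell_h^{-5/2}dh<\infty$, Duhamel's formula gives $|C_t(x,y)|\le C\gamma\la x-y\ra^{-5}$ for $x\ne y$ and $t\le t_*$. If $C\gamma<1$, continuity forces $t_*=\infty$. The diagonal case follows from \eqref{eq:mbound}.
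\end{proof}

\section{The annealed walk}\label{s:walk}

In this section $\gamma$ is small and $\gamma^2\log(1+T)\le B$, where $B$ is fixed and constants may depend on it. We regard path measures as laws of increments.

\subsection{Self-interaction and moments}
In \eqref{eq:Fm}, write $m_t^V$ as the integral over $s$ of $-\partial_s\E^{V\one_{[s,t]}}\bar\xi_t$. This gives the exact formula
\[
F(V^X)=\iint_{s<t}w_{s,t}(X)\,ds\,dt,\qquad w_{s,t}(X)=\gamma^2\Cov^{V^X\one_{[s,t]}}\big(\xi_s(X_s),\xi_t(X_t)\big).
\]
The function $w_{s,t}$ depends only on the increments of $X$ in $[s,t]$. It is covariant under time shifts and invariant under the symmetries of the lattice.

Adding a deterministic function to $w$ does not change $Q_T$. We add $C\gamma^3(1+t-s)^{-2}$ and call the result $W$. By Theorem~\ref{thm:cov}, for suitable constants $C$ and $A$,
\begin{equation}\label{eq:W}
\begin{gathered}
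W_{s,t}=\chi\gamma^2p_{t-s}(X_t-X_s)+O\big(\gamma^3(1+t-s)^{-2}\big),\\
0\le W_{s,t}\le U(t-s),\qquad|w_{s,t}|\le U(t-s),\qquad U(r)=A\gamma^2(1+r)^{-2}.
\end{gathered}
\end{equation}

Let $J$ be an interval of length at most $T$, and let $0\le\tau\le T$. Define $Q_J^\tau$ to be the probability measure whose density with respect to $\mathbf P$ is proportional to
\[
\exp\iint_{s,t\in J,\ 0<t-s\le\tau}W_{s,t}\,ds\,dt .
\]
If $|J|\le\tau$, this is a shift of $Q_{|J|}$. Let $\lambda=2\int_0^TrU(r)\,dr\le2AB$. The interaction across a given time lies in $[0,\lambda]$. So if $J$ is divided at $n$ points into $J_0,\dots,J_n$, then
\begin{equation}\label{eq:quasi}
Q_J^\tau\le e^{n\lambda}\,Q^\tau_{J_0}\otimes\dots\otimes Q^\tau_{J_n}.
\end{equation}

\begin{lemma}\label{lem:mom}
If $[s,s+h]\subset J$ and $h\le\tau+2$, then $Q_J^\tau\big[\sup_{r\le h}|X_{s+r}-X_s|^8\big]\lesssim\ell_h^8$.
\end{lemma}

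\begin{proof}
Pairs in $[s,s+h]$ at distance more than $\tau$ contribute $O(\gamma^2)$ to the interaction. By \eqref{eq:quasi}, we may therefore replace $Q_J^\tau$ by $Q_h$.

Let $\mathsf T_e$ be the unitary shift by $e$ on $L^2(\nu_\rho)$. The Feynman--Kac formula for the environment seen from the walk gives
\[
Z_hQ_h[e^{\theta\cdot X_h}]=(1,e^{h\cL_\theta}1),\qquad\cL_\theta=L+\kappa\sum_{|e|=1}(e^{\theta\cdot e}\mathsf T_e-1)+\gamma(\eta(0)-\rho).
\]
The operator $\cL_0$ is self-adjoint; let $E$ be the top of its spectrum. For $|\theta|\le1$, the symmetric part of $\cL_\theta$ differs from $\cL_0$ by $O(|\theta|^2)$ in norm. Hence $(1,e^{h\cL_\theta}1)\le e^{(E+C|\theta|^2)h}$.

By positivity, $(\phi,e^{r\cL_0}\phi)\le\|\phi\|_\infty^2Z_r$ for bounded $\phi$. Such functions are dense, so $r^{-1}\log Z_r\to E$. By \eqref{eq:W}, $\log Z_{2r}\le2\log Z_r+A\gamma^2\log(1+r)$ for every $r>0$. Iterating this from $r=h$ gives
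\begin{equation}\label{eq:Z}
Eh-C\le\log Z_h\le Eh,\qquad h\le T .
\end{equation}
Thus $Q_h[e^{\theta\cdot X_h}]\lesssim1$ for $|\theta|\le1/\ell_h$. This proves the bound without the supremum. The supremum is handled by dyadic chaining down to unit intervals, on which the law has a bounded density with respect to $\mathbf P$.
\end{proof}

\subsection{Cut times}
We use the representation of pair interactions by random intervals from \cite{MV20,BP22}. Given $X\sim Q_J^\tau$, let $\cA$ be a Poisson process of open intervals $(s,t)\subset J$, called \emph{arcs}, with intensity $W_{s,t}(X)\one\{t-s\le\tau\}$. Take as reference measure the product of $\mathbf P$ and the Poisson process with intensity $U(t-s)\one\{t-s\le\tau\}$. The pair $(X,\cA)$ then has a density proportional to
\begin{equation}\label{eq:arcs}
\prod_{(s,t)\in\cA}W_{s,t}(X)/U(t-s).
\end{equation}
A time is a \emph{cut} if no arc contains it. By \eqref{eq:arcs}, given that $r$ is a cut, the parts of $(X,\cA)$ on the two sides of $r$ are independent, and each has the law associated with its own interval.

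Take independent samples $(X,\cA)$ and $(\tilde X,\tilde\cA)$ for $Q^\tau_J$ and $Q^\tau_{\tilde J}$. For a finite set $R\subset J\cap\tilde J$, let $\varepsilon(R)$ be the probability that $R$ contains no common cut.

\begin{lemma}\label{lem:cut}
Let $R=\{r,r+1,\dots,r+n-1\}$. Then
\[
\varepsilon(R)\le e^{-cn/(1+\tau)}\qquad\text{and}\qquad\varepsilon(R)\lesssim\gamma^2\log(2+h/n),
\]
with $h=\tau$. If $J$ and $\tilde J$ both start at $0$, one may also take $h=r+n$.
\end{lemma}

\begin{proof}
The process $\cA\cup\tilde\cA$ is dominated by a Poisson process of arcs in $J\cup\tilde J$ with intensity $2U(t-s)\one\{t-s\le\tau\}$. For this process, each time is a cut with probability at least $e^{-\lambda}$. These events are independent for times more than $\tau$ apart, which gives the first bound.

For $r'\le r''$ in $R$, the covariance of the two events is at most the mean number of arcs containing both times. This is at most $2A\gamma^2\log(1+h/(1+r''-r'))$. The number of cuts in $R$ thus has mean at least $ne^{-\lambda}$ and variance $\lesssim n^2\gamma^2\log(2+h/n)$. Chebyshev's inequality gives the second bound.
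\end{proof}

Let $R_-$ lie to the left of $R_+$. Let $\sigma_-$ be the last common cut in $R_-$ and $\sigma_+$ the first one in $R_+$. The event $\{\sigma_-=r_-,\,\sigma_+=r_+\}$ requires $r_\pm$ to be common cuts, and otherwise imposes a symmetric condition on the two middle pieces. Given this event, the middle pieces are therefore exchangeable. The four outer pieces are independent of the middle ones and of each other, and each has the law associated with its own interval. This has three consequences.

\begin{enumerate}
\item[(S1)] The laws of the increments between $R_-$ and $R_+$ under $Q_J^\tau$ and $Q_{\tilde J}^\tau$ are within $\varepsilon(R_-)+\varepsilon(R_+)$ in total variation.
\item[(S2)] Let $J=\tilde J$, and let $R_-$ consist of the left endpoint of $J$. Then the joint law of the increments before and after $R_+$ is within $\varepsilon(R_+)$ of the product of its marginals. On the event that $\sigma_+$ exists, changing the sign of the increments after $\sigma_+$ preserves the law.
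\item[(S3)] Let $J=\tilde J=[0,T]$, $0\in R_-$ and $T\in R_+$. If $\phi$ is a bounded function of the increments between $R_-$ and $R_+$, then
\[
\Cov(\phi(X),|X_T|^2)=\E\big[\phi(X)\big(|X_{\sigma_+}-X_{\sigma_-}|^2-|\tilde X_{\sigma_+}-\tilde X_{\sigma_-}|^2\big)\big].
\]
\end{enumerate}
To see (S3), write the covariance as $\E[\phi(X)(|X_T|^2-|\tilde X_T|^2)]$ and expand both squares. The outer pieces are centred and have the same conditional law in the two copies, so their contributions cancel.

\subsection{Proof of Theorem~\ref{thm:clt}}
We follow the mean square displacement as the range $\tau$ of the interaction grows. Set
\[
v(\tau)=\frac{Q^\tau_{[0,T]}[|X_T|^2]}{8T},\qquad\hat v(\tau)=\frac{Q_\tau[|X_\tau|^2]}{8\tau}.
\]
Then $v(0)=\kappa$ and $v(T)=\hat v(T)$. By Lemma~\ref{lem:mom}, $\hat v$ is bounded on $[1,T]$.

\begin{lemma}\label{lem:BM}
Consider a sequence along which $\gamma\to0$, $\tau\to\infty$ and $\hat v(\tau)\to D'$, with arbitrary $s\in[0,T-\tau]$. Under $Q^\tau_{[0,T]}$, the process $\tau^{-1/2}(X_{s+\tau r}-X_s)$, $r\in[0,1]$, converges in law to the Brownian motion with generator $D'\Delta$. Moreover $v(\tau)\to D'$.
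\end{lemma}

\begin{proof}
Lemma~\ref{lem:mom} gives tightness, continuity of the limit points, and uniform integrability of the squares. By Lemma~\ref{lem:cut}, $\varepsilon(R)\to0$ for sets of $\lfloor\delta\tau\rfloor$ consecutive points, for each fixed $\delta>0$.

First consider $Q_\tau$. By (S2), the increments of a limit point before $r$ and after $r+\delta$ are independent. By continuity, it has independent increments. Applying (S1) to $[0,\tau]$ and its translates shows that the increments are stationary in $(0,1)$, hence in $[0,1]$. The limit is therefore a Brownian motion. It is centred and isotropic by lattice symmetry, and its variance identifies the generator as $D'\Delta$. For general $T$ and $s$, apply (S1) with $J=[0,T]$ and $\tilde J=[s,s+\tau]$.

Now divide $[0,T]$ into $\lceil T/\tau\rceil$ intervals of equal length $h\in[\tau/2,\tau]$, and let $\Xi_i$ be the increments of $X$ over them. The first part gives $\E|\Xi_i|^2=8D'h+o(\tau)$, uniformly in $i$. By the sign change in (S2),
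\[
|\E\,\Xi_i\cdot\Xi_j|\le\|\Xi_i\|_4\|\Xi_j\|_4\,\varepsilon(R)^{1/2}
\]
for any $R$ between the two intervals. For $|i-j|\ge2$ this is $\lesssim\tau\min(\gamma,e^{-c|i-j|})$. For $|i-j|=1$ we first remove a piece of length $\delta\tau$, and obtain $O(\sqrt\delta\,\tau)+o(\tau)$. Summing over $i$ and $j$ gives $v(\tau)\to D'$.
\end{proof}

The function $v$ is absolutely continuous, and
\begin{equation}\label{eq:vprime}
v'(\tau)=\frac1{8T}\int_0^{T-\tau}\Cov\big(W_{s,s+\tau},|X_T|^2\big)\,ds,
\end{equation}
where the covariance is taken under $Q^\tau_{[0,T]}$. We apply (S3). Let $R_-$ consist of $0$ and the points $s,s-1,\dots$ in $[0,T]$. Let $R_+$ consist of $T$ and the points $s+\tau,s+\tau+1,\dots$ in $[0,T]$.

By Lemma~\ref{lem:cut}, $(\sigma_+-\sigma_-)/(1+\tau)$ has exponential tails. With Lemma~\ref{lem:mom} and the Cauchy--Schwarz inequality, this gives $\|X_{\sigma_+}-X_{\sigma_-}\|_4\lesssim\ell_\tau$. In particular,
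\begin{equation}\label{eq:vbound}
|v'(\tau)|\lesssim\gamma^2/(1+\tau).
\end{equation}

Take a sequence as in Lemma~\ref{lem:BM} and put $\Xi=X_{s+\tau}-X_s$. By Lemma~\ref{lem:cut}, both $s-\sigma_-$ and $\sigma_+-s-\tau$ are $o(\tau)$ in probability. By Lemma~\ref{lem:mom}, $X_{\sigma_+}-X_{\sigma_-}-\Xi$ is then $o(\sqrt\tau)$ in probability, and hence in $L^2$. The same holds for $\tilde X$. So (S3) and \eqref{eq:W} give
\[
\Cov\big(W_{s,s+\tau},|X_T|^2\big)=\chi\gamma^2\Cov\big(p_\tau(\Xi),|\Xi|^2\big)+o(\gamma^2/\tau).
\]
If $G'$ is a centred Gaussian vector in $\R^4$ with covariance $2D'\,\mathrm{Id}$, then
\[
\Cov\big(e^{-|G'|^2/4},|G'|^2\big)=\frac8{(1+D')^2}\Big(\frac{D'}{1+D'}-D'\Big)=-8\psi(D').
\]
Every sequence with $\gamma\to0$ and $\tau\to\infty$ has a subsequence as in Lemma~\ref{lem:BM}. That lemma, the local limit theorem and \eqref{eq:vprime} therefore give
\[
v'(\tau)=-\frac{\chi\gamma^2}{16\pi^2(1+\tau)}\Big[\Big(1-\frac\tau T\Big)\psi(v(\tau))+o(1)\Big]
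\]
as $\gamma\to0$ and $\tau\to\infty$, uniformly in $T$.

We integrate this identity. By \eqref{eq:vbound}, a bounded range of $\tau$ contributes $O(\gamma^2)$, and so does the term $\tau/T$. As a function of $b=\chi\gamma^2\log(1+\tau)/(16\pi^2)$, we thus have
\[
v=\kappa-\int_0^b\psi(v)\,db'+o(1),
\]
uniformly for $\tau\le T$. Since $\psi$ is Lipschitz on $[0,\infty)$, Gronwall's inequality gives $v(T)\to\cD(a)$. Lemma~\ref{lem:BM} with $\tau=T$ completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:two}}
Let $\hat Q_t(q)=Q_t[e^{iq\cdot X_t}]$. The following bound takes the place of a heat kernel estimate for the annealed walk.

\begin{lemma}\label{lem:fourier}
For $0<r\le T$, we have $\int_0^r|\hat Q_t(q)|\,dt\lesssim(\omega(q)+1/r)^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:arcs}, given $\cA$, the increments of $X$ on the set of cuts are those of a free walk, independent of the other increments. Hence $|\hat Q_t(q)|\le\E e^{-\kappa\omega(q)\Lambda}$, where $\Lambda$ is the Lebesgue measure of the set of cuts in $[0,t]$.

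Let $\Pi$ be a Poisson process of arcs in $[0,T]$ with intensity $U$, and let $\Lambda_t$ be the measure of its set of cuts in $[0,t]$. The time $t$ is a cut of $\Pi$ with probability at least $e^{-\lambda}$. Given this event, the arcs of $\Pi$ in $[0,t]$ form a Poisson process with intensity $U$, which dominates $\cA$. So
\[
|\hat Q_t(q)|\le e^\lambda\,\E\big[\one\{t\text{ is a cut of }\Pi\}\,e^{-\kappa\omega(q)\Lambda_t}\big].
\]
The indicator is the derivative of $\Lambda_t$. The integral over $[0,r]$ is therefore at most $e^\lambda\int_0^re^{-\kappa\omega(q)h}\,dh$.
\end{proof}

\emph{Proof of (a) and (b).} The lower bound on $p$ gives $K(r,y)\lesssim k_r(y):=\int_{|r|}^\infty p_h(y)(1+h)^{-1}dh$. Consequently
\[
K[V^{x+X},V']\lesssim\gamma^2\int_0^TH_s(x+X_s)\,ds,\qquad H_s=\gamma^{-1}\int|V'_t|*k_{t-s}\,dt .
\]
Since $\|V'\|\le\gamma$, the Fourier transform satisfies $|\hat H_s|\le\int_\R\hat k_r\,dr\le2/\omega$.

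Expand the $n$-th moment as an integral over ordered times. The integrand is nonnegative, so we may apply \eqref{eq:quasi} at these times. We then pass to Fourier variables and integrate over the time increments using Lemma~\ref{lem:fourier}. With $\epsilon=T^{-1/2}$, $q_{n+1}=0$, and distances taken on the torus, the result is
\begin{equation}\label{eq:moments}
\E K[V^{x+X},V']^n\le n!\,(C\gamma^2)^n\int\prod_{j=1}^n\frac{dq_j}{|q_j-q_{j+1}|^2\,(|q_j|+\epsilon)^2}.
\end{equation}
For $0<\alpha\le1$ we have
\[
\int\frac{dq}{|q-q'|^2(|q|+\epsilon)^{2+\alpha}}\le\frac C\alpha\,(|q'|+\epsilon)^{-\alpha}.
\]
To check this, treat separately $|q|\le|q'|/2$, $|q|\ge2(|q'|+\epsilon)$ and the remaining region.

Insert $1\lesssim(|q_1|+\epsilon)^{-\alpha}$ into \eqref{eq:moments} and integrate over $q_1,\dots,q_n$ in turn. The $n$-th moment is then at most $C\,n!\,(C_1\gamma^2/\alpha)^nT^{\alpha/2}$. Choose $\alpha=2cC_1\gamma^2$. The exponential series is bounded by $2CT^{cC_1\gamma^2}\lesssim1$, which proves (a).

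In (b), the law of $x$ is bounded by a constant times a translate of $p_T$. This adds the factor $e^{-T\omega(q_1)}$ to \eqref{eq:moments}. For $n=2$, rescaling $q_1,q_2$ by $\epsilon$ bounds the integral by
\[
\iint_{\R^4\times\R^4}\frac{e^{-c|q_1|^2}\,dq_1\,dq_2}{|q_1-q_2|^2\,|q_2|^2\,(1+|q_2|)^2}<\infty .
\]

\emph{Proof of (c).} We have $p[V^X,V^{X'}]=\gamma^2\iint_{[0,T]^2}p_{|s-s'|}(X_s-X'_{s'})\,ds\,ds'$. Let $S_j$ be the part of the double integral where $\max(s,s')\in[2^j,2^{j+1})$. For $0<\delta\le1/2$, let $S_j^\delta$ be the part of $S_j$ where $|s-s'|\ge\delta2^j$. Then $S_j^\delta\lesssim\delta^{-2}$.

We first bound $S_j-S_j^\delta$. Let $t=2^j$, $\max(s,s')\in[t,2t)$ and $h=|s-s'|\le t/2$. Apply \eqref{eq:quasi} to $X$ at the times $r,s$ and to $X'$ at the times $r',s'$. Averaging over $r,r'\in[0,t/2]$ and using Lemma~\ref{lem:fourier}, we get
\[
\E p_h(X_s-X'_{s'})\lesssim\int\frac{e^{-h\omega(q)}\,dq}{(1+t\omega(q))^2}\lesssim t^{-2}\log(2+t/h).
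\]
Hence $\E(S_j-S^\delta_j)\lesssim\delta\log(1/\delta)$, and in particular $\E S_j\lesssim1$. There are $O(\gamma^{-2})$ values of $j$. It is therefore enough to study $\chi\gamma^2\sum_jS_j^\delta$, with the sum over $1\le2^j\le T/4$, and then to let $\delta\to0$.

\emph{The mean.} By (S1) and Lemma~\ref{lem:cut}, the laws of $X$ on $[0,2^{j+1}]$ under $Q_T$ and $Q_{2^{j+2}}$ are $O(\gamma^2)$ apart in total variation. Suppose that $j\to\infty$ and $\chi\gamma^2\log(2^j)/(16\pi^2)\to b$. Then Theorem~\ref{thm:clt} and the local limit theorem give $\E S_j^\delta\to c_\delta(\cD(b))$, where
\[
c_\delta(r)=\frac1{16\pi^2}\iint_{s,s'>0}\frac{\one\{1\le\max(s,s')<2,\ |s-s'|\ge\delta\}}{(|s-s'|+r(s+s'))^2}\,ds\,ds' .
\]
By bounded convergence,
\[
\chi\gamma^2\sum_j\E S_j^\delta\to\frac{16\pi^2}{\log2}\int_0^ac_\delta(\cD(b))\,db .
\]
As $\delta\downarrow0$, $c_\delta(r)$ increases to $\log2/(16\pi^2r(1+r))$. This is the required constant.

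\emph{The variance.} Let $j'\ge j+3$. In $S_{j'}^\delta$, replace $X_s$ by $X_s-X_{s\wedge2^{j+2}}$, and likewise for $X'$. By Lemma~\ref{lem:mom} and the bound on $\|\nabla p\|_\infty$, this changes $S_{j'}^\delta$ by at most $C_\delta2^{-(j'-j)/2}$ in $L^1$. The new variable depends only on the increments after time $2^{j+2}$, whereas $S_j^\delta$ depends only on those before time $2^{j+1}$. Applying (S2) and Lemma~\ref{lem:cut} to each path gives
\[
|\Cov(S_j^\delta,S_{j'}^\delta)|\le C_\delta\big(\gamma^2+2^{-|j-j'|/2}\big).
\]
This bound is trivial for $|j-j'|\le2$. Summing over $j$ and $j'$ gives $\Var(\gamma^2\sum_jS_j^\delta)\le C_\delta\gamma^2\to0$, which proves (c).\qed

\end{document}
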